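# The Severi problem for del Pezzo surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every complex del Pezzo surface, the integral curves of a given class and a given positive geometric genus form an irreducible variety, if there are any.

## 1. Introduction

Let $X$ be a smooth complex del Pezzo surface and $\beta\in\operatorname{Pic}X$. The Severi variety $V_g(\beta)\subset|\beta|$ is the locally closed set of integral curves of geometric genus $g$. The Severi problem asks whether it is irreducible. The best previous results known to us are the following.

* **All genera, $K_X^2\ge6$.** Harris [H] treated $\mathbb P^2$, and Shevchishin [Sh] and Tyomkin [Ty] treated Hirzebruch surfaces. Christ, He and Tyomkin [CHT] treated a class of toric surfaces that includes all toric del Pezzo surfaces.
* **Genus zero.** Testa [Te] proved irreducibility for $K_X^2\geq2$, and for general $X$ of degree one when $\beta\ne-K_X$. Beheshti, Lehmann, Riedl and Tanimoto [BLRT] extended this to every $X$ when $-K_X\cdot\beta\ge3$.
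* **Few nodes.** Greuel, Lossen and Shustin [GLS] and Ballico [Ba] proved irreducibility when the number of nodes is small compared with the positivity of $\beta$.

We settle the remaining cases, namely positive genus on surfaces of degree at most five, with no restriction on the number of nodes.

**Theorem.** *For every smooth complex del Pezzo surface $X$, every class $\beta$ and every $g\ge1$, the variety $V_g(\beta)$ is irreducible or empty.*

The same then holds for the open subset of nodal curves. The hypothesis $g\geq1$ cannot be dropped: in degree one, $V_0(-K_X)$ and $V_0(-2K_X)$ can be reducible (§2.3).

**Method.** The starting point is the technique of Treger [Tr], which goes back to [H] and was developed in [CH, Va]. One prescribes the intersection with a fixed line until a hyperplane section forces the line to split off, and then identifies the residual curve by a dimension count. We split off a smooth anticanonical curve instead. As in Bujokas's work on $E\times\mathbb P^1$ [Bu], it appears through étale covers.

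The resulting limit may be nonreduced, and we do not try to deform it. We use it to construct a holomorphic function whose zeros give a boundary divisor of the Severi variety (§3). This lets us degenerate every component to rational curves (§4). We then show that the monodromy on the nodes of rational curves is the full symmetric group (§5). Connectedness in codimension one, used in [Tr] and in genus zero in [BLRT], takes us from a generic surface to every surface (§6).

Besides standard facts, we use two results:

* $V_0(\beta)$ is irreducible or empty when $-K_X\cdot\beta\ge3$ [Te, BLRT].
* A general rational plane curve of given degree is nodal, and the monodromy on its nodes is the full symmetric group [H; HM, §6E].

## 2. Preliminaries

Blowing up a general point and pulling back $\beta$ replaces $V_g(\beta)$ by a dense open subset. So **we assume $K_X^2=1$**. Put $A=-K_X$, and call $e=A\cdot\beta$ the *degree* of $\beta$.

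Call $X$ *generic* if it is the blow-up of eight points of $\mathbb P^2$ whose coordinates are algebraically independent over $\mathbb Q$. All generic surfaces are conjugate under $\operatorname{Aut}\mathbb C$. On a generic surface, the singular members of $|A|$ are twelve nodal curves.

### 2.1. Classes

Write $(d;m_1,m_2,\dots)$ for $dH-\sum m_iE_i$, with exponents denoting repetition. An integral curve is either nef or a $(-1)$-curve. For a suitable blow-down to $\mathbb P^2$, a nef class satisfies $m_1\ge\dots\ge m_8\ge0$ and $d\ge m_1+m_2+m_3$. It is therefore a nonnegative integral combination of
$$H,\qquad F=(1;1),\qquad Q=(2;1,1),\qquad A_i=(3;1^i)\quad(3\le i\le8).\tag{1}$$
These have degrees $3,2,4,9-i$ respectively, and $A_8=A$. A class of degree $2$ and square $0$ is a *conic class*; it defines a conic bundle $X\to\mathbb P^1$.

### 2.2. Deformations

We recall standard facts; see [HM, §3B], [CH, §2] and [Va]. Let $W$ be an irreducible family of integral curves of degree $e$ and genus $g$. Let $f:Y\to X$ be the normalization of a general member, $R$ the zero divisor of $df$, and $N=\omega_Y\otimes f^*A$.

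**(D1)** The map $\dot f\mapsto\dot f\wedge df$ embeds the tangent space $TW$ in $H^0(N(-R))$. Thus $\dim W\le h^0(N)=e+g-1$. Every component of $V_g(\beta)$ has exactly this dimension.

**(D2)** Let $D\in|A|$ be smooth and distinct from $f(Y)$. Suppose that the points of $f^{-1}(D)$ outside a subset $S$ have fixed images as the curve varies. Then $TW\subset H^0(\omega_Y(S))$, and the residue at a point of $S$ is a nonzero multiple of the velocity of its image along $D$. Indeed, write locally $f=(x,u^w)$, with $D$ the first axis. Then $\dot f\wedge df=w\dot x\,u^{w-1}du$.

**(D3)** Let $W$ be a component of $V_g(\beta)$. If $e\ge2$, then $N$ is base point free. So the general member is immersed, avoids any given finite set, and is transverse to any given curve. If $e\ge3$, then $N$ is very ample. So the branches at each singular point are pairwise transverse, and each node can be moved in any direction.

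**(D4)** Let $f$ be a stable map that contracts no component and is an embedding near each node, with ramification divisor $R$ in the smooth locus. Its obstruction space is dual to $H^0(f^*K_X(R))$. If this vanishes, the space of stable maps is smooth at $f$, also relative to any deformation of $X$. This holds in particular when $R=0$.

Let $c:\overline M_g(X,\beta)\to|\beta|$ send a stable map to its image cycle.

**Lemma 1.** *Let $e\ge3$, and let $W\subset|\beta|$ be an irreducible family of cycles of genus $g$ stable maps, with $\dim W\ge e+g-2$. Its general member is of one of three types:*

* *(0) an integral curve of genus $g$;*
* *(I) a general member of a component of $V_{g-1}(\beta)$;*
* *(II) a sum $C_1+C_2$ of distinct curves, where $(C_1,C_2)$ is general in a product of components of $V_{g_1}(\beta_1)$ and $V_{g_2}(\beta_2)$, and $g_1+g_2=g$.*

*Proof.* Write the general member as $\sum_{i=1}^r m_iC_i$, where $C_i$ has degree $e_i$ and genus $g_i$. Then $\sum g_i\le g$, and $\dim W\le\sum(e_i+g_i-1)$ by (D1). Hence
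$$r+\sum(m_i-1)e_i+\Big(g-\sum g_i\Big)\le2.$$
Apart from the listed types, this allows only $r=1$, $m_1=2$, $e_1=1$, which has $e=2$. ∎

For a stable map of genus $g$ we have
$$g-1=\sum_j(g_j-1)+\nu+\sum_T\big(p_a(T)-1+k_T\big).\tag{2}$$
Here the $g_j$ are the geometric genera of the noncontracted components, and $\nu$ counts the nodes lying on no contracted component. The last sum runs over the maximal connected contracted subcurves $T$, and $T$ meets the rest of the curve in $k_T$ points. By stability each term of that sum is at least $1$, with equality only if $p_a(T)=k_T=1$.

**Lemma 2.** *Let $f$ be a stable map of genus $g$ with cycle $C$. Suppose it is a limit of maps from smooth curves to $X$ or to deformations of $X$.*

* *(a) If $C$ is integral of genus $g$, then $f$ is its normalization.*
* *(b) If $C$ is integral and immersed of genus $g-1$, then $f$ is its normalization with two points glued.*
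* *(c) If $C=C_1+C_2$ with distinct integral $C_i$ and $g_1+g_2=g$, then $f$ consists of the two normalizations glued at one point.*

*Proof.* Everything follows from (2), once we exclude a subcurve $T$ with $p_a(T)=k_T=1$ in (b). Choose a local function $\ell$ on the surface, or on the family of surfaces, that restricts to a coordinate on the branch carrying $T$. In a nearby smooth curve, a neighbourhood of $T$ becomes a genus one surface with one boundary circle. The function $\ell$ maps it to a disc with degree one, which is impossible. ∎

### 2.3. Degree at most two

By (1), the classes to consider are $(-1)$-curves, $F$, $A$, $A_7$ and $2A$.

The first two have arithmetic genus $0$. The classes $A$ and $A_7$ have arithmetic genus $1$. For them $V_1$ is dense in the linear system and $V_0$ is nonempty.

The system $|2A|$ has arithmetic genus $2$. It presents $X$ as a double cover of a quadric cone, branched at the vertex and along a smooth connected curve. Its integral members come from planes missing the vertex. The singular ones among these form an open subset of the irreducible surface of planes tangent to the branch curve. Hence $V_2(2A)$ and $V_1(2A)$ are irreducible, and $\overline{V_2}\supset\overline{V_1}\supset V_0$. **This proves the theorem for $e\le2$.**

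On the surface $w^2=z^3+x^6+y^6$, the variety $V_0(2A)$ is reducible. One component consists of the curves $z=ax^2+by^2$ for which the cubic $(as+b)^3+s^3+1$ has a double root. Another is obtained by smoothing one of the three nodes of the reducible curve $z=\sqrt[3]{2}\,xy$. By (D4) these rational curves deform, so $V_0(2A)$ is nonempty on a generic surface.

## 3. A boundary divisor

**Proposition 3.** *Let $X$ be generic, $e\ge3$ and $g\ge1$, and let $V$ be a component of $V_g(\beta)$. Then $\overline V\setminus V$ contains a divisor of $\overline V$.*

Let $\overline M\subset\overline M_g(X,\beta)$ be the closure of the set of normalizations of members of $V$. The map $c:\overline M\to\overline V$ is proper, and it is bijective over $V$.

### Step 1. Splitting off an anticanonical curve

Fix a smooth $D\in|A|$. By (D2), the fibres of the restriction map $V\to|\mathcal O_D(\beta)|=\mathbb P^{e-1}$ have dimension at most $g$. So the map is dominant, with general fibre of dimension $g$.

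Choose a very general $P\in|\mathcal O_D(\beta)|$. It is reduced, and

$(*)$ no nonempty proper subdivisor of $P$ is cut out by a curve on $X$.

Let $B$ be a component of the fibre over $P$. Its closure lies in the linear system of curves that either cut out $P$ or contain $D$. In that system, containing $D$ is a hyperplane condition. Hence $\overline B$ contains an irreducible family $W$ of dimension $g-1$ whose members contain $D$.

Choose an irreducible family of stable maps that dominates $W$ and consists of limits of normalizations of members of $B$. After shrinking and a finite base change, its dual graph is constant and its components are labelled. Let $f$ be a general member, and put $C_0=c(f)$.

### Step 2. The shape of the limit

Let $Z_1,\dots,Z_a$ be the connected components of $f^{-1}(D)$ that dominate $D$. Then $a\geq1$ and $p_a(Z_i)\ge1$.

Every other connected component of $f^{-1}(D)$ maps to a point. Near it, the intersection number with $D$ is conserved under deformation. Since $P$ is reduced, these components lie over distinct points of $P$, and each meets just one noncontracted branch, which is transverse to $D$.

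Let $Y_j$ be the normalizations of the components that are neither contracted nor mapped into $D$. Let $g_j$ be the genus of $Y_j$. Let $S_j\subset Y_j$ be the set of points lying on $\bigcup Z_i$, and put $s_j=|S_j|$ and $n_j=g_j+s_j-1$. As in (2),
$$g-1=\sum_i\big(p_a(Z_i)-1\big)+\sum_jn_j+\varepsilon,\qquad\varepsilon\ge0.\tag{3}$$
Here $\varepsilon=0$ exactly when every node and every contracted component lies on $\bigcup Z_i$.

Let $Y_j'$ be the normalization of $f(Y_j)$, of genus $g_j'\le g_j$. Let $S_j'\subset Y_j'$ consist of the points over $D$ all of whose preimages lie in $S_j$, and put $s_j'=|S_j'|\le s_j$. The remaining points of $Y_j'$ over $D$ are transverse intersections at distinct points of $P$. So $s_j'\ge1$ by $(*)$.

Let $W_j$ be the family in which $f(Y_j)$ moves. By (D2), $\dim W_j\le g_j'+s_j'-1\le n_j$. With (3) this gives
$$g-1=\dim W\le\sum\dim W_j\le\sum n_j\le g-1.$$
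Equality holds throughout, with four consequences.

1. We have $\varepsilon=0$. Each $Z_i$ consists of an étale cover $D_i\to D$ and of contracted rational trees, each attached to $D_i$ once.

2. We have $\dim W_j=n_j$, and the curves $f(Y_j)$ vary independently: they give a general point of $\prod W_j$.

3. We have $g_j'=g_j$ and $s_j'=s_j$, so $Y_j\to Y_j'$ is totally ramified over $S_j'$. If its degree is $m_j$, Riemann–Hurwitz gives $(m_j-1)(2g_j-2+s_j)\le0$. So if $2g_j-2+s_j>0$, then $m_j=1$. In that case $n_j\geq1$, and by item 2 the curve $f(Y_j)$ has multiplicity one in $C_0$.

4. Suppose $(g_j,s_j)=(0,2)$. By (D2), both points of $S_j$ move along $D$. A positive linear combination of them has constant class, so their images are distinct. By item 2, their images also differ from those of every other $S_l$. A contracted tree in $Z_i$ meets at least two branches of the $Y$'s, by stability. Hence $Y_j$ is attached directly to $\bigcup D_i$ at both points.

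Let $G$ be the union of the $D_i$ and of those $Y_j$ with $2g_j-2+s_j>0$. The other $Y_j$ have type $(0,1)$ or $(0,2)$. We obtain the following description.

> The curve $f(G)$ consists of $D$ and of components of multiplicity one in $C_0$. The domain of $f$ is obtained from $G$ by attaching trees of rational curves. Each tree meets $\bigcup D_i$ either once, or twice at points with distinct images.

Suppose that the domain of $f$ is smooth for every choice of $D$. Then $g=1$, and $\overline M$ contains an étale cover of degree $e$ of every smooth $D\in|A|$. The pencil $|A|$ is not isotrivial. So the $j$-invariant is a nonconstant regular function on the normalization of $V$. Its polar divisor on the normalization of $\overline V$ proves the proposition.

From now on, assume that the domain of $f$ is singular.

### Step 3. The fibre of $c$ through $f$

Regard each tree as a genus zero stable map, marked at its attaching points. Replace it by any genus zero pointed stable map with the same cycle and the same images of the marked points, and leave $G$ unchanged. The resulting maps form a compact set $\mathcal R\subset c^{-1}(C_0)$ containing $f$.

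**Claim.** *$\mathcal R$ is open in $c^{-1}(C_0)$.*

Call a stable map with cycle $C_0$ *tame* if

* (a) every connected contracted subcurve has arithmetic genus $0$, and
* (b) every connected subcurve mapping into $D$ has arithmetic genus at most $1$.

Tameness is preserved under generization. Every member of $\mathcal R$ is tame, because no connected contracted subcurve of a tree meets $\bigcup D_i$ twice.

In a tame map, consider a node with a branch on a component that dominates a component of $f(G)$. Let $x\in X$ be the image of the node. By (a) and stability, the connected component of the fibre over $x$ through this node meets a second noncontracted branch.

Then $x$ is a singular point of $(C_0)_{\rm red}$. Otherwise both branches would map to the same curve. That is impossible for a curve of multiplicity one, and for $D$ it contradicts (b).

Now take a one-parameter family in $c^{-1}(C_0)$ with special member in $\mathcal R$. Its general member is tame. After base change, normalize the total space along the nodes that persist. This splits the family into families of pointed stable maps with smooth general fibre.

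Consider one of these that dominates a component of $f(G)$. Its general fibre is either the normalization of that component or an étale cover of $D$, and it is marked at points over $\operatorname{Sing}(C_0)_{\rm red}$. There are only finitely many such pointed maps. So this family is constant, including its special fibre, because moduli spaces of pointed stable maps are separated.

Thus $G$ and all the nodes on it persist. The general member therefore lies in $\mathcal R$, which proves the claim.

### Step 4. A holomorphic function

Choose disjoint small bidiscs $U_x$ around the singular points $x$ of $(C_0)_{\rm red}$. Choose their first coordinates $\ell_x$ so that $(C_0)_{\rm red}\cap U_x$ consists of branches through $x$, each a finite cover of $\{|\ell_x|<4\}$ branched only at $x$.

On each component of $G$, the preimage of $\{|\ell_x|\le3\}$ is a union of discs. Each disc has a coordinate $z$ with $z^\mu=\ell_x$ for some $\mu\geq1$. By Step 3, every node on $G$ is the centre of such a disc.

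For a map in $\mathcal R$, delete the part of $G$ outside these discs. Call the connected components of what remains the *pieces*. Each piece is a disc, two discs joined at a node, or a rational tree with discs attached. So each has arithmetic genus zero.

The boundary circles persist for all stable maps $f'$ in a neighbourhood $\mathcal N$ of $\mathcal R$. They are the components of $\{|\ell_x\circ f'|=3\}$ that map near $f(G)$. The pieces therefore persist as well.

Near each circle, $z=(\ell_x\circ f')^{1/\mu}$ is a coordinate. Use it to glue in a cap $\{|z|\ge3^{1/\mu}\}\cup\{\infty\}$. Each piece becomes a closed nodal curve $\Sigma$ of genus zero, varying in a flat holomorphic family.

For each cap of $\Sigma$ and each choice of the root $z$, there is a unique meromorphic function $u$ on $\Sigma$ such that its only pole is the point $\infty$ of that cap and $u-z$ vanishes there. It varies holomorphically with $f'$, since $H^1(\Sigma,\mathcal O)=0$.

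For $f'\in\mathcal N$ with smooth domain, define
$$\phi(f')=\prod_{\Sigma}\ \prod_{u}\ \prod_{p,q}\big(u(p)-u(q)\big).$$
Here $p$ runs over the points of the piece that map to $\bigcup_x\{\ell_x=1\}$, and $q$ over those that map to $\bigcup_x\{\ell_x=2\}$, both with multiplicity. The product runs over all choices, so $\phi$ is single-valued and holomorphic. It has two further properties.

*It is nowhere zero.* When the domain is smooth, $u:\Sigma\to\mathbb P^1$ is an isomorphism, and $p\ne q$.

*It tends to zero as $f'\to f$.* The functions $u$ converge on the pieces, so all factors stay bounded. The domain of $f$ has a node on $G$, over some $x$. Take a disc centred at this node, and the function $u$ belonging to its cap. This function is constant on all the other components of $\Sigma$. By Step 3 those components contain a noncontracted branch over $x$, and hence points with $\ell_x=1$ and $\ell_x=2$. The corresponding factor tends to zero.

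Finally, pass to the normalizations, $\overline M^\nu\to\overline V^\nu$. Choose a point over $f$, and let $w\in\overline V^\nu$ be its image. The fibre over $w$ is connected by Zariski's theorem. By Step 3 it maps into $\mathcal R$. By properness, the preimage of some neighbourhood $O$ of $w$ maps into $\mathcal N$.

Thus $1/\phi$ is a holomorphic function on the part of $O$ lying over $V$, and it is unbounded near $w$. Since $O$ is normal, the complement of that part cannot have codimension at least two. This proves Proposition 3. ∎

## 4. Lowering the genus

**Proposition 4.** *Let $X$ be generic and $g\ge1$. The closure of every component $V$ of $V_g(\beta)$ contains a component of $V_{g-1}(\beta)$.*

*Proof.* We use induction on $e$. The case $e\le2$ is §2.3.

Let $e\ge3$. By Proposition 3 and Lemma 1, $\overline V$ contains a divisor of type (I) or (II). Type (I) is what we want. So suppose that $\overline V\supset V_1+V_2$, where $V_i$ is a component of $V_{g_i}(\beta_i)$, $g_1+g_2=g$ and $g_1\ge1$.

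By induction, $\overline{V_1}$ contains a component $V_1'$ of $V_{g_1-1}(\beta_1)$. Take general $C_1'\in V_1'$ and $C_2\in V_2$. They are distinct, since $e\ge3$ forces one of them to move. The curve $C_1'$ is immersed: use (D3) in degree at least two, and the genericity of $X$ in degree one.

Let $C_1\in V_1$ tend to $C_1'$. By Lemma 2(c), $\overline M$ contains maps consisting of the normalizations of $C_1$ and $C_2$ glued at a point. Let $f\in\overline M$ be a limit of these.

By Lemma 2(b), the limit of the normalizations of $C_1$ is the normalization of $C_1'$ with two points glued. Keeping track of the attaching point of $C_2$ adds at most a contracted three-pointed rational curve. So $f$ has a nonseparating node and no contracted subcurve of positive genus.

Nearby maps also have no contracted subcurve of positive genus. By (2), any such map with cycle $C_1'+C_2$ has at most one contracted component, and that component has three nodes. All its nodes lie over singular points of $C_1'+C_2$. There are finitely many such maps. Hence $c$ is quasi-finite near $f$.

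Near $f$, the locus in $\overline M$ where the nonseparating node persists is cut out by one equation. Its image therefore contains a divisor of $\overline V$. For the members of this divisor, the geometric genera of the components add up to less than $g$. By Lemma 1 it has type (I). ∎

## 5. Monodromy of the nodes

In this section $X$ is generic. Let $U(\beta)\subset\overline M_0(X,\beta)$ be the open set of maps whose cycle is a reduced nodal curve. Such maps contract no component. By (D4), $U(\beta)$ is smooth, and the maps with smooth domain are dense in it. For $e\ge3$ it is irreducible or empty, by [Te, BLRT].

The nodes of the image that do not come from nodes of the domain form a covering space of $U(\beta)$, of degree $p_a(\beta)$. We may compute its monodromy group $\operatorname{Mon}(\beta)$ at any point of $U(\beta)$.

**Proposition 5.** *If $\beta$ is nef and big and $e\ge3$, then $U(\beta)\neq\emptyset$ and $\operatorname{Mon}(\beta)$ is the full symmetric group.*

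### 5.1. Two tools

**Lemma 6.** *Let $C$ be an integral nodal rational curve of degree at least two, and let $L$ be a smooth rational curve through a node $n$ of $C$. Form a stable map $f_0$ by gluing $L$ to the normalization of $C$ at a branch of $n$ transverse to $L$.*

*Then the local monodromy at $f_0$ is transitive on the nodes that arise where the other branch of $n$ meets the two glued branches. It fixes every node that arises from a transverse crossing of two branches away from the glued point.*

*Proof.* The pull-back of $T_X$ to the normalization of $C$ is globally generated, and $H^1(T_X|_L)=0$. Hence $H^1(f_0^*T_X)=0$. The smoothing parameter $t$ of the glued node is therefore one of a set of local coordinates on the smooth space $\overline M_0$.

In suitable local coordinates on $X$, depending on the map, the two glued branches deform to $xy=t$. Parametrize the other branch by $v$. The nodes in question are the solutions of $x(v)y(v)=t$.

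Both $x(v)$ and $y(v)$ vanish at the origin of the $(v,\text{moduli})$ space. So this equation defines a smooth, hence irreducible, germ, which is finite over the moduli space. This gives transitivity. Transverse crossings define local sections, so they are fixed. ∎

**Lemma 7.** *Let $\pi$ be a conic bundle on a surface. Consider a family of immersions $f$ of $\mathbb P^1$ that avoid the critical points of $\pi$, such that $h=\pi\circ f$ has a constant number of branch points. Let $\Lambda\subset H^0(N)$ be the space of first-order deformations in this family, where $N$ is the normal bundle. Let $Z$ be the part of the ramification divisor of $h$ over one branch point. Then $\Lambda\to H^0(N|_Z)$ has rank at most one.*

*Proof.* The differential $d\pi$ identifies $N|_Z$ with $\mathcal O_Z$, and identifies a normal vector field with $\dot h|_Z$. No branch point splits. So near each point of $Z$ we can write $h=b(t)+v^r$, with the same function $b(t)$ at all these points. Hence $\dot h|_Z$ is the constant $\dot b$. ∎

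We will use the following construction. Let $\beta=F'+\beta'$, where $F'$ is a conic class with conic bundle $\pi$. Let $C$ be an integral nodal rational curve of class $\beta'$, with $k=F'\cdot C\ge1$. Gluing $C$ at a general point $y$ to the conic through $y$ gives a point of $U(\beta)$.

Its nodes are the nodes of $C$, together with the set $I$ of the other $k-1$ intersection points with the conic. Letting $y$ vary shows:

$(**)$ *If the map $\mathbb P^1\to\mathbb P^1$ induced by $\pi$ on the normalization of $C$ has monodromy $\mathfrak S_k$, then $\operatorname{Mon}(\beta)$ contains $\mathfrak S(I)$, acting trivially on the nodes of $C$.*

The hypothesis holds if $k\le2$, or if the cover is simply branched.

### 5.2. Degree three

By (1), the classes are $H$, $A_6$, $F+A$, $A_7+A$ and $3A$. The class $H$ is trivial. Up to renumbering, the next three equal $F+E$, where $E$ is the $(-1)$-curve
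$$(2;0,1^5),\qquad(3;0,2,1^6),\qquad(5;1,2^6,1)$$
respectively. The map $E\to\mathbb P^1$ is projection from the first blown-up point $x_1$, of degree $2$, $3$ or $4$.

The plane cubic and quintic have only double points, so only finitely many lines have total ramification at least two on their normalizations. For the cubic, $x_1$ is a general point of the plane. For the quintic, we may move $x_1$ to a general point of the quintic itself. So in both cases the cover is simply branched for some configuration of points, and hence for the generic one. Now apply $(**)$.

For $3A$, write $3A=A_7+E$ with $E=(6;2^7,3)$. Contracting $E_8$ gives a double plane $w^2=\Phi$, with $\Phi$ a quartic form. The image of $E$ is an integral bianticanonical curve with a triple point. It therefore has an equation $w=q$, with $q$ a quadratic form.

Thus $\Phi=q^2-\Psi$, where the quartic $\{\Psi=0\}$ has a triple point and is birational to $E$. Conversely, a general pair $(\Psi,q)$, with the triple point of $\Psi$ at a fixed point, gives such a surface. So we may take $(\Psi,q)$ generic over $\mathbb Q$.

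A general tangent line $L$ to $\{\Phi=0\}$ lifts to a rational curve $C_L$ of class $A_7$ with one node $n$. It meets $E$ transversely at four points $y_1,\dots,y_4$, corresponding to $L\cap\{\Psi=0\}$. Glue at $y_1$. The nodes are then $n,y_2,y_3,y_4$.

Let $L_0$ be the tangent line to $\{\Psi=0\}$ at a point where $q=\Psi=0$. It is also tangent to $\{\Phi=0\}$ there. For generic $(\Psi,q)$, each of $\Psi|_{L_0}$ and $\Phi|_{L_0}$ has one double root and two simple roots. This is clear for $\Psi$, and follows for $\Phi$ by scaling $q$ towards $0$.

So $E$ passes through the node of $C_{L_0}$, transversely to both branches, and meets $C_{L_0}$ transversely elsewhere. By Lemma 6, the transposition $(n\ y_2)$ lies in $\operatorname{Mon}(3A)$ when $L$ is near $L_0$ and $y_1,y_2$ are the two points near the node.

The variety of tuples $(\Psi,q,L,y_1,y_2)$ is irreducible. To see this, choose $(L,y_1,y_2)$, and then choose $\Psi$ subject to linear conditions. Next choose a point with $s\neq0$ on the irreducible curve $s^2=\Psi|_L$. Finally, require $s=q|_L$ to be tangent to this curve at that point, which imposes two independent affine linear conditions on $q$.

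All generic tuples are therefore conjugate under $\operatorname{Aut}\mathbb C$. This conjugation preserves monodromy groups, since they are Galois groups. So $(n\ y_i)\in\operatorname{Mon}(3A)$ for each $i=2,3,4$, and $\operatorname{Mon}(3A)=\mathfrak S_4$.

### 5.3. Degree four

By (1), the nef and big classes of degree four are the following. Each is a sum of two conic classes.

| Class | Decomposition |
|---|---|
| $Q$ | $(1;1)+(1;0,1)$ |
| $A_5$ | $(1;1)+(2;0,1^4)$ |
| $F+A_7$ | $(1;0,1)+(3;2,0,1^5)$ |
| $H+A$ | $(2;1^4)+(2;0^4,1^4)$ |
| $2A_7$ | $(1;1)+(5;1,2^6)$ |
| $A_6+A$ | $(1;0^7,1)+(5;2^6,1,0)$ |
| $F+2A$ | $(2;0,1^4)+(5;3,1^4,2^3)$ |
| $A_7+2A$ | $(2;1^3,0^4,1)+(7;2^3,3^4,1)$ |
| $4A$ | $(1;1)+(11;3,4^7)$ |

Write $\beta=F'+F''$, let $\pi$ be the conic bundle of $F'$, and let $C\in|F''|$ be general. Then $k=F'\cdot F''=\beta^2/2\le8$. By $(**)$, it suffices to show that $h=\pi|_C$ has monodromy $\mathfrak S_k$ when $3\le k\le8$.

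Some singular fibre of $\pi$ has both components meeting $C$. Otherwise we could contract, in each singular fibre, a component disjoint from $C$. This would give two conic classes with product $k$ on a Hirzebruch surface, which forces $k=1$.

So there is a $(-1)$-curve $E$ in a fibre of $\pi$ such that $m=E\cdot C$ satisfies $1\le m\le k/2$. Contract $E$ to a point $x$ of a surface $X'$. The curve $C$ becomes an immersed curve with normal bundle $\mathcal O(m)$. It has $m$ branches at $x$, centred at points $a_1,\dots,a_m\in C$, with distinct tangents.

Now vary both $x\in X'$ and the member of the pencil $|F''|$ on $\operatorname{Bl}_xX'$. Since $X$ is generic and $C$ is general, the number $b$ of branch points of $h$ is locally constant. The space $\Lambda$ of first-order deformations contains:

* a section with divisor $a_1+\dots+a_m$, obtained by keeping $x$ fixed;
* for each $\xi\in T_xX'$, a section whose value at each $a_i$ is $\xi$ modulo the tangent to that branch.

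Hence $\Lambda$ is base point free and separates the $a_i$. It therefore maps $C$ birationally onto a plane curve of degree $m$ (a line if $m=1$).

By Lemma 7, each divisor $Z$ maps scheme-theoretically to a point of this plane curve. The multiplicity of a point is at least the sum of the degrees of the $Z$ mapping to it. A point of multiplicity $\mu$ lowers the genus by at least $\mu-1$. Therefore
$$2k-2-b=\sum_Z(\deg Z-1)\le\binom{m-1}{2}.$$
For $3\le k\le8$ and $m\le k/2$, this gives $b>k$.

In particular some $Z$ has degree one, so the monodromy group contains a transposition. The group is also primitive. Indeed, a composition of rational functions of degrees $k_1,k_2\ge2$ has at most $2k_1+2k_2-4\le k_1k_2$ branch points. A primitive group containing a transposition is the full symmetric group.

### 5.4. Degree at least five

Write $\beta$ as a sum of the classes (1). If $\beta=dH$, the assertion is the classical result on plane curves. Otherwise we claim that
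$$\beta=F'+\beta',\qquad\text{with } F'\text{ a conic class and }\beta'\text{ nef and big.}$$

To get $\beta'$ nef, it suffices to find a partial sum that stays nef after subtracting a conic class. The following classes have this property:

* $F$, $A_3$ and $A_4$, from which we subtract $F$.
* Every nef class of degree four, by the table.
* $H+A_i$ and $A_6+A_i$ for $i\ge6$. Here $H-F$ and $A_6-F$ are $(-1)$-curves $E$ on the blow-up of the first $i$ points, and $A_i+E$ is nef.

Every sum of degree at least five, other than $dH$, has one of these as a partial sum.

If the resulting $\beta'$ is not big, then $\beta'=rF''$ for a conic class $F''\neq F'$, with $r\ge2$. In that case use $\beta=F''+\big(F'+(r-1)F''\big)$ instead. This proves the claim.

The class $\beta'$ has degree at least three. By induction on $e$, a general $C\in V_0(\beta')$ exists and is nodal. By (D3), the tangent space to $V_0(\beta')$ is all of $H^0(N)$, and $N$ is very ample. Lemma 7 then shows that $\pi$ is simply branched on the normalization of $C$. So $\operatorname{Mon}(\beta)\supset\mathfrak S(I)$ by $(**)$.

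Let $n$ be any node of $C$. By (D3), it lies on a smooth fibre $L$ of $\pi$, and $L$ is transverse to at least one branch at $n$. Let the gluing point $y$ approach $n$ along that branch.

Lemma 6 gives an element of $\operatorname{Mon}(\beta)$ that sends $n$ into $I$ and fixes the other nodes of $C$. Together with $\mathfrak S(I)$, it generates $\mathfrak S(I\cup\{n\})$. This holds for every $n$, so $\operatorname{Mon}(\beta)$ is the full symmetric group. Proposition 5 is proved. ∎

## 6. Proof of the theorem

By §2.3 we may assume that $e\ge3$ and $V_g(\beta)\neq\emptyset$. Then $\beta$ is nef and big.

### Generic surfaces

By Proposition 4 and the irreducibility of $V_0(\beta)$, the closure of every component of $V_g(\beta)$ contains $V_0(\beta)$. By Proposition 5, a general $C\in V_0(\beta)$ is nodal.

The nodes of $C$ can be smoothed independently [Ta]. Thus $\overline{V_g(\beta)}$ is, near $C$, a union of smooth branches, one for each set of $g$ nodes to be smoothed. Moving $C$ in a loop takes each branch to a branch of the same irreducible component. By Proposition 5, these loops permute the branches transitively. Hence $V_g(\beta)$ is irreducible.

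### Arbitrary surfaces

Let $\mathcal X\to S$ be a family of del Pezzo surfaces over a smooth connected curve, with $\mathcal X_0=X$ and with very general fibre generic. It is obtained by moving the eight points along a line. The systems $|\beta|$ form a projective bundle over $S$, by Kodaira vanishing.

By (D4), the space of birational immersions of smooth genus $g$ curves of class $\beta$ into the fibres is smooth over $S$. Its very general fibre is irreducible, so the space itself is irreducible. Let $\mathcal M$ be its closure in the relative space of stable maps. Put $\mathcal V=c(\mathcal M)$, and let $\mathcal W$ be the normalization of $\mathcal V$.

The fibres $\mathcal V_0$ and $\mathcal W_0$ have pure dimension $e+g-1$. By (D3), $\mathcal V_0$ contains every component of $V_g(\beta)$. So it suffices to prove that $\mathcal W_0$ is irreducible.

The fibre $\mathcal W_0$ is connected in codimension one. To see this, cut $\mathcal W$ by $e+g-2$ general hyperplanes in a projective embedding over $S$. The general fibre of the result is an irreducible curve by Bertini's theorem, so its special fibre is connected by Zariski's theorem. That special fibre meets every component of $\mathcal W_0$ and avoids any given subset of codimension two.

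Suppose $\mathcal W_0$ is reducible. Then two of its components meet along a divisor. Let $w$ be a general point of that divisor, and let $C\in|\beta|$ be its image. Lemma 1 applies to $C$. By Lemma 2, there are finitely many maps $f\in\mathcal M$ over $C$. None contracts a component or has a nontrivial automorphism. We check that each is unobstructed, using (D4).

* **Type (0).** By (D1), $h^0(N(-R))\ge h^0(N)-1$. Since $N$ is very ample, $\deg R\le1$. So $f^*K_X(R)$ has negative degree.

* **Type (I).** By (D3), $C$ is immersed with pairwise transverse branches. So $f$ is an embedding near its node, and $R=0$.

* **Type (II).** We may assume that $C_1$ has degree at least two. By (D3), it is immersed and meets $C_2$ transversely at smooth points of $C_2$. The curve $C_2$ is either immersed or a cuspidal member of $|A|$. In both cases $f^*K_X(R)$ has negative degree on the first component and nonpositive degree on the second. It therefore has no nonzero sections.

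So over a neighbourhood of $C$, the space $\mathcal M$ is smooth over $S$, and it is finite and birational over $\mathcal V$. Hence it coincides there with $\mathcal W$. It follows that $\mathcal W_0$ is smooth at $w$, a contradiction. This proves the theorem. ∎
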